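\documentclass[a4paper,11pt,reqno]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\hc}{\mathrm{h.c.}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{The free energy of the two dimensional Bose gas to second order,\\ from zero temperature through the critical region}
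\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the free energy density of the dilute Bose gas in two dimensions up to an error $o(\rho^2\delta^2)$, where $\delta\approx 2/|\log(\rho\fa^2)|$. The result holds at all temperatures up to $11/10$ of the Berezinskii--Kosterlitz--Thouless temperature, and hard disks are allowed. At low temperature it is the Bogoliubov formula, of which only the upper bound was known. At higher temperature the answer is given by the infinite-volume pressure of the classical complex $\Phi^4_2$ field.
\end{abstract}

\section{Introduction}

The thermodynamics of a dilute Bose gas in the plane, with density $\rho$ and scattering length $\fa$, is governed by the small parameter
\[
\delta=\frac{2}{|\log(\rho\fa^2)|+\log|\log(\rho\fa^2)|}.
\]
The leading term $2\pi\rho^2\delta$ of the ground state energy density was predicted by Schick \cite{Sch} and proved by Lieb and Yngvason \cite{LY}. The term of order $\rho^2\delta^2$, see Mora and Castin \cite{MC}, was proved by Fournais, Girardot, Junge, Morin and Olivieri \cite{FGJMO}.

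At positive temperature the relevant scale is the Berezinskii--Kosterlitz--Thouless temperature $T_c=4\pi\rho/|\log\delta|$. Deuchert, Mayer and Seiringer \cite{DMS,MS} showed that for $T\le C\rho$ the free energy density is
\begin{equation}\label{eq:DMS}
f(\rho,T)=f_0(\rho,T)+2\pi\rho^2\delta\big(2-[1-T/T_c]_+^2+o(1)\big),
\end{equation}
where $f_0$ belongs to the ideal gas. At the next order, Bogoliubov theory suggests
\begin{equation}\label{eq:fB}
f_B(\rho,T)=2\pi\rho^2\delta\Big(1+\Big(\gamma+\frac14+\frac{\log\pi}2\Big)\delta\Big)+\frac{T}{(2\pi)^2}\int_{\R^2}\log\Big(1-e^{-\sqrt{k^4+8\pi\rho\delta k^2}/T}\Big)\dd k,
\end{equation}
with Euler's constant $\gamma$. Haberberger and Junge \cite{HJ} recently proved
\begin{equation}\label{eq:HJ}
f\le f_B+C\rho^2\delta\,(\delta|\log\delta|+T/T_c)^2\qquad\text{for }T\le cT_c .
\end{equation}
This resolves the order $\rho^2\delta^2$ from above when $T\ll\delta^{1/2}T_c$. To our knowledge, no lower bound of this precision was known at positive temperature. The three-dimensional analogue is known in both directions, but only far below the critical temperature \cite{HHNST,HHST,FGJMOT}.

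We prove the lower bound that matches \eqref{eq:HJ}. We also identify the terms contained in its error $(T/T_c)^2$, and thereby determine $f$ up to $o(\rho^2\delta^2)$ for all $T\le\frac{11}{10}T_c$.

The additional terms come from a classical field. It has long been argued in physics that the gas near $T_c$ is described by the classical $|\phi|^4$ model, see \cite{PRS,PS}, and \cite{RBR} for recent work. Rigorous derivations of classical fields from Bose gases begin, in two dimensions, with \cite{LNR} and the work of Fr\"ohlich, Knowles, Schlein and Sohinger, who obtained the local $\Phi^4_2$ theory in \cite{FKSS}. The admissible interactions were extended in \cite{JR,Liang}. These works treat a fixed torus and an interaction whose range is much longer than the distance between particles. Here the gas is dilute and the thermodynamic limit is taken first.

\subsection{Setting and Main Result}

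Let $v:\R^2\to[0,\infty]$ be radial, measurable and supported in $B(0,R)$. Its scattering length $\fa>0$ is defined by the solution of $(-\Delta+\frac12v)\varphi=0$ that equals $\log(|x|/\fa)$ for $|x|>R$, see \cite{LY}. We consider bosons with Hamiltonian
\[
H_N=\sum_{i=1}^N-\Delta_i+\sum_{i<j}v(x_i-x_j).
\]
Let $f(\rho,T)$ and $p(\mu,T)$ be the free energy density and the pressure in the thermodynamic limit. They do not depend on the boundary conditions, and $f(\rho,T)=\sup_\mu(\mu\rho-p(\mu,T))$ \cite{Rue,Rob}.

We define the classical pressure by lattice approximation. On $b\Z^2$ we write $\int=b^2\sum_x$. The lattice Laplacian has symbol $e_k=4b^{-2}\sum_j\sin^2(bk_j/2)$, and $\int_k$ stands for $(2\pi)^{-2}\int_{[-\pi/b,\pi/b]^2}\mathrm dk$. For complex fields on the torus of side $L$ put
\begin{align*}
\cP_b(A)&=\int_k\log e_k+\lim_{L\to\infty}\frac1{L^2}\log\int e^{-\int(|\nabla\phi|^2+\frac12|\phi|^4-A|\phi|^2)}\prod_x\frac{b^2\,\mathrm d^2\phi_x}{\pi},\\
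P_b(X)&=\cP_b(X+2D_b)-D_b^2-XD_b,\qquad D_b=\int_k\frac1{e_k+1},\qquad P(X)=\lim_{b\to0}P_b(X).
\end{align*}
The existence of the last limit is part of the proof. In the usual language, $P(X)+\frac1{4\pi}$ is the pressure of the interaction $\frac12{:}|\phi|^4{:}-(X+1){:}|\phi|^2{:}$ for the free field of unit mass.

The coupling at energy $E$ and the thermal coupling $g_T$ are
\[
g(E)=\frac{8\pi}{\log(4e^{-2\gamma}/E\fa^2)},\qquad\frac1{g_T}=\frac1{g(T)}-y_0,\qquad y_0=\frac{4-\gamma+\log2\pi}{8\pi}.
\]
With the universal constants $c_1,c_2$ given in \eqref{eq:c12}, set
\begin{equation}\label{eq:pPhi}
\begin{gathered}
p_\Phi(\mu,T)=\frac\pi{24}T^2+g_TT^2\big(P(X)+\omega X+\omega^2\big)-\frac{\mu^2}{16\pi}-c_2g_T^2T^2,\\
\omega=\frac1{4\pi}\log\frac1{g_T},\qquad X=\frac\mu T\Big(\frac1{g_T}+\frac1{4\pi}\Big)-2\omega+c_1g_T .
\end{gathered}
\end{equation}
Finally, $\mu_0=T\log(1-e^{-4\pi\rho/T})$ is the chemical potential of the ideal gas.

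\begin{theorem}\label{thm:main}
There are an absolute constant $\eta>0$ and constants $c,C>0$, depending only on $R/\fa$, such that the following holds for $\rho\fa^2\le c$.
\begin{enumerate}[label=(\roman*)]
\item If $0<T\le T_c$, then
\[
-C\rho^2\delta\Big(\delta^{1+\eta}+\frac{T^2}{T_c^2}\Big)\le f(\rho,T)-f_B(\rho,T)\le C\rho^2\delta\Big(\delta|\log\delta|+\frac T{T_c}\Big)^2 .
\]
\item If $\rho\delta^{3/4}\le T\le\frac{11}{10}T_c$, then
\[
\Big|f(\rho,T)-\max_{\mu_0\le\mu\le\rho\delta|\log\delta|}\big(\mu\rho-p_\Phi(\mu,T)\big)\Big|\le C\rho^2\delta^{2+1/15}.
\]
\end{enumerate}
In particular, $f$ is determined up to $O(\rho^2\delta^{2+\eta})$ for all $T\le\frac{11}{10}T_c$.
\end{theorem}

\begin{remark}
\begin{enumerate}[label=\bf\arabic*.]
\item The upper bound in (i) is \eqref{eq:HJ}, which we obtain again along the way. The lower bound in (i) and both bounds in (ii) are new. Letting $T\to0$ recovers the expansion of \cite{FGJMO} for compactly supported $v$.
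\item For $T$ comparable to $T_c$ and $T\le T_c$, \eqref{eq:DMS} gives $f-f_B\approx-2\pi\rho^2\delta(T/T_c)^2$. So $f_B$ cannot be accurate to second order there, and a different formula is needed. Part (ii) improves the error $o(\rho^2\delta)$ of \eqref{eq:DMS} by more than a full power of $\delta$.
\item Theorem~\ref{thm:p} below and convexity show that the density satisfies $\rho/T-\omega\to P'(X)$ in the dilute limit at fixed $X$, wherever $P$ is differentiable. This is the universal equation of state proposed in \cite{PS}. We do not prove that a phase transition occurs.
\item The exponents are not optimal. The proof gives $\eta=1/2500$, whereas the next term at $T=0$ should be of order $\rho^2\delta^3$ up to logarithms \cite{MC}. We do not reach second order for $T>\frac{11}{10}T_c$.
\end{enumerate}
\end{remark}

\subsection{Lattice model and proof idea}

We work with the pressure. From now on
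\[
E=\max(|\mu|,T),\qquad g=g(E),\qquad\cL=|\log g|,\qquad\beta=1/T,
\]
and $E\fa^2$ is small. We write $A\lesssim B$ for $A\le C\cL^CB$. For $\mu>0$ the Bogoliubov pressure is
\[
p_B=\frac{\mu^2}{16\pi}\log\frac{8e^{-2\gamma-1/2}}{\mu\fa^2}+p_{\rm th},\qquad p_{\rm th}=-\frac T{(2\pi)^2}\int_{\R^2}\log\big(1-e^{-\beta\sqrt{k^4+2\mu k^2}}\big)\dd k .
\]

\begin{theorem}\label{thm:p}
\begin{enumerate}[label=(\alph*)]
\item If $|\mu|\le g^{1/1000}T$, then $|p-p_\Phi|\lesssim(|\mu|+gT)^2\big(g^{1/4}+|\mu/T|^{1/2}\big)$.
\item If $\mu\ge g\cL T$, then $-Cg\cL^2(\mu^2+T^2)\le p-p_B\le C(g^\eta\mu^2+g\cL^2T^2)$.
\end{enumerate}
\end{theorem}

As in \cite{FGJMO,HJ}, the first step is to soften the interaction. We need a comparison in both directions, and we compare with a lattice gas. Let $[\psi(x),\psi^*(y)]=b^{-2}\delta_{xy}$ on $b\Z^2$ and
\[
H^b=\cK+W,\qquad\cK=\int\nabla\psi^*\cdot\nabla\psi,\qquad W=\frac\lambda2\int\psi^{*2}\psi^2,\qquad\cN=\int\psi^*\psi .
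\]
Denote its pressure by $p^b$. We fix a large absolute constant $M$ and choose
\begin{equation}\label{eq:lattice}
g^{3M}\le b\sqrt E\le g^M,\qquad\frac1\lambda=\frac1g-\ell(E),\qquad\ell(E)=\int_k\frac1{2(e_k+E)} .
\end{equation}
Then $\lambda=g(1+O(g\cL))$. Since $M$ is large, errors of the form $g^{-C}(b\sqrt E)^c$ with absolute $c,C$ are negligible.

\begin{proposition}\label{prop:lattice}
Under \eqref{eq:lattice} we have $|p-p^b|\le Cg^{10}E^2$.
\end{proposition}

The main step concerns $T\gg|\mu|$. The free energy is then much larger than the error we allow, and we do not localize into boxes with condensation. Instead we raise the temperature while keeping $\lambda T$ almost fixed, until the lattice gas becomes classical. The derivative of $\beta p^b$ along this path involves only the nonzero Matsubara frequencies. These can be expanded, whatever the static field does. This is a rigorous form of the dimensional reduction used in physics, see e.g.\ \cite{AMT}. The remainders are controlled by Schwinger--Dyson equations and positivity, in the spirit of \cite{BFS}.

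\begin{lemma}\label{lem:flow}
Assume \eqref{eq:lattice} and $|\mu|\le g^{1/2000}T$. Let $p^b_\Phi$ be \eqref{eq:pPhi} with $P$ replaced by $P_{b\sqrt{g_TT}}$. Then $|p^b-p^b_\Phi|\lesssim(|\mu|+gT)^2\big(g^{1/4}+|\mu/T|^{1/2}\big)$.
\end{lemma}

The remaining temperatures are low enough for Bogoliubov theory in small boxes.

\begin{lemma}\label{lem:low}
Assume \eqref{eq:lattice}. If $\mu\ge gT$, then $p^b\ge p_B-Cg\cL^2(\mu^2+T^2)$. If $\mu\ge g^{1/1000}T$, then $p^b\le p_B+Cg^{1/200}\mu^2$.
\end{lemma}

The two regimes are joined by the asymptotics of the classical pressure.

\begin{lemma}\label{lem:large}
For large $X$ and $b=X^{-3(M+1)}$ we have $P_b(X)=\frac{X^2}2+\frac X{4\pi}(\log2X-1)+O(\log^2X)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:p}]
Fix $X$. For small $t>0$, take $T=1$, hard disks with $g_T=t$, and the $\mu$ that corresponds to $X$. The pressure $p$ does not depend on $b$. By Proposition~\ref{prop:lattice} and Lemma~\ref{lem:flow}, $P_b(X)$ therefore varies by at most
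\[
\varepsilon(t)=C|\log t|^C(1+|X|)^2\,t\,\big(t^{1/4}+|tX|^{1/2}\big)
\]
on the interval $t^{3M}\le b\le t^{M+1}$. Summing over $t,t/2,t/4,\dots$ shows that $P(X)$ exists and that $|P_b(X)-P(X)|\le C\varepsilon(t)$ for $b\le t^{M+1}$. This proves (a). The choice $t=X^{-3}$ shows that Lemma~\ref{lem:large} also holds for $P$.

By Lemma~\ref{lem:low}, only the upper bound for $\mu\le g^{1/1000}T$ remains in (b). In this case $X$ is large and comparable to $\mu/gT$. Inserting the asymptotics of $P$ gives
\[
p_\Phi=\frac\pi{24}T^2+\frac{\mu T}{4\pi}\Big(\log\frac{2\mu}T-1\Big)+\frac{\mu^2}{2g_T}+\frac{3\mu^2}{16\pi}+O(g\cL^2T^2).
\]
On the other hand, a Mellin transformation yields
\begin{align*}
p_{\rm th}&=\frac1{4\pi}\int_0^\infty\frac{\sqrt{s^2+\mu^2}-\mu}{e^{\beta s}-1}\dd s\\
&=\frac\pi{24}T^2+\frac{\mu T}{4\pi}\Big(\log\frac{2\mu}T-1\Big)+\frac{\mu^2}{16\pi}\Big(\log\frac\mu{4\pi T}+\gamma-\frac12\Big)+O\Big(\frac{\mu^3}T\Big).
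\end{align*}
Hence $p_\Phi-p_B=O(g\cL^2T^2+\mu^3/T)$, and (b) follows from (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For all parameters used below, $g=4\pi\delta(1+o(1))$. We also use $|\partial_\mu p_{\rm th}|\le CT\log(2+T/\mu)$.

(i) Let $T\le c_0T_c$ with a small $c_0$. Then Theorem~\ref{thm:p}(b) applies on $I=[2\pi\rho\delta,8\pi\rho\delta]$. Write $p_B=\mu^2/2g_0+r(\mu)$, with $g_0$ chosen so that $r=p_{\rm th}$ at $\mu=4\pi\rho\delta$. Then
\[
g_0=4\pi\delta\Big(1+\Big(\gamma+\frac14+\frac{\log\pi}2\Big)\delta+O(\delta^2\cL)\Big),\qquad|r'|\le C(\rho\delta+T\cL)\ \text{ on }I .
\]
Since $\mu\rho-p_B=\frac12g_0\rho^2-(\mu-g_0\rho)^2/2g_0-r(\mu)$, its maximum over $I$ is $f_B+O(\rho^2\delta^3\cL+\delta T^2\cL^2)$. At the endpoints of $I$ it is smaller by $c\rho^2\delta$. So the concave function $\mu\rho-p$ attains its supremum in $I$, and (i) follows. For $c_0T_c\le T\le T_c$, both $f$ and $f_B$ equal $-\frac\pi{24}T^2+O(\rho^2\delta)$ by \eqref{eq:DMS}, which suffices.

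(ii) For $\mu<0$ the density is at most that of the ideal gas \cite{Gin}. Hence $\mu\rho-p$ is nondecreasing for $\mu\le\mu_0$. At $\mu_1=\rho\delta|\log\delta|$, Theorem~\ref{thm:p}(b) gives
\[
p(\mu_1,T)\ge\frac\pi{24}T^2+c\mu_1\rho\cL-C\mu_1\rho>p(0,T)+\mu_1\rho .
\]
So the supremum is attained in $[\mu_0,\mu_1]$. Since $|\mu_0|\le2T\delta^{10/11}$, the error in Theorem~\ref{thm:p}(a) is $\lesssim\rho^2(\delta^{2+1/8}+\delta^{20/11+1/4})$ on this interval.
\end{proof}

\section{Preliminaries}

\subsection{Superstability}

For a rectangle $B$ of lattice sites, $\cK_B,W_B,\cN_B$ contain only the bonds and sites in $B$.

\begin{lemma}\label{lem:stab}
Let $0<\theta\le1$ and $m>0$ satisfy $\lambda\cL\le c\theta$ and $\log(\theta/mb^2)\le C\cL$. If the sides of $B$ are at least $\sqrt{\theta/m}$, then
\[
\theta\cK_B+W_B-m\cN_B\ge-|B|m^2\Big(\frac1{2\lambda}+\frac{C\cL}\theta\Big).
\]
\end{lemma}

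\begin{proof}
Dividing by $\theta$, we may assume $\theta=1$. Cut $B$ into cells $\Delta$ with sides comparable to $c_0m^{-1/2}$, or into single sites if $b$ exceeds this length. For small $c_0$, the nonzero Neumann eigenvalues $e_k$ of a cell exceed a large multiple of $m$, while $|\Delta|^{-1}\le Cm$. Let $a_k$ be the annihilation operators of the real Neumann eigenfunctions. Expanding $\int|\psi^2-a_0^2/|\Delta||^2\ge0$ gives
\[
W_\Delta\ge\frac\lambda{2|\Delta|}\Big(a_0^{*2}a_0^2+\sum_{k\ne0}(a_0^{*2}a_k^2+\hc)\Big).
\]
Consider $n\le n_*=\lceil10m|\Delta|/\lambda\rceil$ particles. We have $a_0^{*2}a_0^2\ge n(n-1)-2n\sum_{k\neq0}a_k^*a_k$. By Cauchy--Schwarz, the $k$-th pair term, including its prefactor, is at least $-\frac14e_ka_k^*a_k-Cm^2e_k^{-1}(a_k^*a_k+1)$. The kinetic energy absorbs all terms $a_k^*a_k$, so the ground state energy satisfies
\[
E_\Delta(n)\ge\frac{\lambda n(n-1)}{2|\Delta|}-Cm^2|\Delta|\cL .
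\]
Minimizing $E_\Delta(n)-mn$ gives the claim for $n\le n_*$. For larger $n$, superadditivity gives $E_\Delta(n)\ge\lfloor n/n_*\rfloor E_\Delta(n_*)\ge mn$.
\end{proof}

\subsection{Thermal kernels}

Let $T=1$. We write $z=(\tau,x)$ with $\tau\in\R/\Z$, and always represent $\tau$ in $(0,1]$. Put $h(\tau,\epsilon)=\epsilon e^{-\tau\epsilon}/(1-e^{-\epsilon})$, so that $\int_0^1h\dd\tau=1$. We use three kernels:
\begin{gather*}
C'(z)=\int_ke^{ikx}\,\frac{h(\tau,e_k)-1}{e_k},\qquad U(z)=-\int_ke^{ikx}\,\partial_\epsilon h(\tau,e_k),\\
G(z)=C'(z)-C'(0)+G_0(x),\qquad\text{where }G_0(x)=\int_k\frac{\cos kx-1}{e_k}.
\end{gather*}
The kernel $C'$ inverts $\partial_\tau-\Delta$ on functions of zero time average, and $U=-\partial_\tau(C'*C')$. Both have zero time average.

The lattice heat kernel satisfies $q_t(x)\le C_A(t+b^2)^{-1}e^{-A|x|/\sqrt{t+b^2}}$ for every $A$. Moreover,
\begin{equation}\label{eq:kernel}
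|C'|+|U|\lesssim\Theta,\qquad\Theta(z)=\frac{e^{-c|x|/\sqrt{\tau+b^2}}}{\tau+b^2}+\frac{e^{-c|x|/\sqrt{1+b^2}}}{1+b^2}.
\end{equation}
These bounds follow by shifting the $k$-contour. For $b\le1$ one first separates $e^{-\tau\epsilon}-(\epsilon+1)^{-1}$ from the symbol of $C'$ and $(\tau\epsilon-1)e^{-\tau\epsilon}$ from that of $U$. What remains is analytic near $[0,\infty)$ and $O((1+|\epsilon|)^{-2})$.

As $b\to0$, the kernels $G$ and $U$ converge to
\[
G_\infty(z)=\frac1{4\pi}\sum_{n\ge0}\Big(\frac{e^{-x^2/4(\tau+n)}}{\tau+n}-\frac1{n+1}\Big),\qquad U_\infty=\frac1{4\pi}+\frac12x\cdot\nabla_xG_\infty .
\]
The constants in \eqref{eq:pPhi} are
\begin{equation}\label{eq:c12}
c_1=\frac1{8\pi^2}-\frac{y_0}{2\pi}-2i_{20}-4i_{11},\qquad c_2=2i_{21}-\frac{c_1}{4\pi},
\end{equation}
where, with integrals over $(0,1]\times\R^2$ and $j=1,2$,
\begin{gather*}
i_{j1}=\int U_\infty(-z)G_\infty(z)^jG_\infty(-z)\dd z,\\
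i_{20}=\lim_{\varepsilon\to0}\Big[\int_{\tau>\varepsilon}U_\infty(-z)G_\infty(z)^2\dd z+\frac{\gamma+\log2\varepsilon}{32\pi^2}\Big].
\end{gather*}

\begin{lemma}\label{lem:I}
Let $I_{jl}=\int U(-z)G(z)^jG(-z)^l\dd z$ and $\ell=\ell(1)$. Up to errors $O(b^c)$ as $b\to0$,
\[
I_{10}=\frac1{16\pi},\quad I_{01}=\frac{y_0-\ell}2-\frac5{16\pi},\quad I_{20}=\frac\ell{4\pi}+i_{20},\quad I_{11}=i_{11},\quad I_{21}=i_{21}.
\]
\end{lemma}

\begin{proof}
In the first two integrals $G$ may be replaced by $C'$. Then $I_{10}=\frac12\int_k\partial_\epsilon^2h(1,e_k)$, which tends to $1/16\pi$. Next, $\int_0^1h^2\dd\tau=1+w(\epsilon)$ with
\[
w(\epsilon)=\frac\epsilon2\coth\frac\epsilon2-1=\sum_{n\ge1}\frac{2\epsilon^2}{\epsilon^2+4\pi^2n^2}.
\]
Hence $I_{01}=-\int_kw'(e_k)/2e_k$. The symbol of $I_{01}+\ell/2$ decays like $\epsilon^{-2}$. Its continuum value follows from $\int_0^sw'(\epsilon)\epsilon^{-1}\dd\epsilon=\frac12(1+\gamma+\log\frac s{2\pi})+o(1)$.

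In the other three integrals, $U$ decays exponentially in $x$. On $\varepsilon\le\tau\le1-\varepsilon$, with $\varepsilon$ a small power of $b$, the kernels converge at a power rate. For small $\tau$ we have, uniformly in $b$,
\[
G(z)=q_\tau(x)+O(\log(2+|x|)),\quad G(-z)=O(\tau+|x|),\quad U(-z)=\tfrac1{4\pi}+O(b^c+\tau+|x|).
\]
Together with \eqref{eq:kernel}, this shows that the remaining times contribute a power of $b$, apart from the term $\frac1{4\pi}\int q_\tau^2$ in $I_{20}$. That term is matched by $\ell=\int_0^\infty e^{-2\tau}\int q_\tau(x)^2\dd x\dd\tau$.
\end{proof}

\section{Proof of Lemma~\ref{lem:flow}}

In Sections~\ref{sec:mom}--\ref{sec:vir} we use units with $T=1$. We work on a torus whose side $L$ tends to infinity with all else fixed, and omit terms that vanish in this limit. In place of \eqref{eq:lattice} we only assume, for a fixed $M_1$,
\begin{equation}\label{eq:ass}
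\begin{gathered}
g^{M_1}\le\lambda\le Cg,\qquad g^{M_1}\le b\le g^{-M_1},\\
\kappa:=|\mu|+\lambda^{1/2}\min(1,b^{-1})\le\min(Cg^{1/2000},b^{-2}).
\end{gathered}
\end{equation}
Put $\sigma=|\mu|+\lambda$, so that $\sigma\le2\kappa$. Let $\av\cdot$ be the Gibbs state of $H=H^b-\mu\cN$, and write $\rho=\av{\psi^*\psi}$ and $\rho_2=\av{\psi^{*2}\psi^2}$ for the expectations at one site.

\subsection{Moments of the local density}\label{sec:mom}

Let $\chi(x)=e^{-\sqrt\kappa|x|}$, $Y=\kappa\int\chi\psi^*\psi$ and $s_j=\av{(1+Y)^j}$.

\begin{lemma}\label{lem:mom}
We have $\lambda s_1\lesssim\sigma$, and $\lambda^js_j\lesssim\sigma^2\kappa^{j-2}$ for each fixed $j\ge2$.
\end{lemma}

\begin{proof}
\emph{First moment.} Let $\av\cdot_\alpha$ be the Gibbs state of $H_\alpha=H-\alpha Y$, with $\alpha\in\{0,2\}$. The energy--entropy inequality \cite[Section 5.3]{BR} states that
\[
\av{A^*[A,H_\alpha]}_\alpha\le\av{A^*A}_\alpha\log\frac{\av{AA^*}_\alpha}{\av{A^*A}_\alpha}.
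\]
Apply it to $A=a(\sqrt\chi\,e^{ikx}/L)$, for which $[A,A^*]=L^{-2}\int\chi$. Use $y\log(1+1/y)\le sy+e^{-s}$ with $s=e_k/2$, sum over $k$, and take real parts. We have $|\nabla\chi|\le C\sqrt\kappa\chi$, $\int\chi\le C/\kappa$ and $\int_ke^{-e_k/2}\le C\kappa^2/\lambda$. The IMS formula therefore gives
\[
\Big\langle\int\chi\,\big(\nabla\psi^*\cdot\nabla\psi+\lambda\psi^{*2}\psi^2\big)\Big\rangle_\alpha\le C\av Y_\alpha+C\kappa/\lambda .
\]
Apply Lemma~\ref{lem:stab} on cells of side about $\kappa^{-1/2}$, with $m$ a large multiple of $\kappa$. It bounds the left side below by $2C\av Y_\alpha-C''\kappa/\lambda$. Thus
\begin{equation}\label{eq:first}
\av Y_\alpha\le C\kappa/\lambda,\qquad\av{\nabla\psi^*\cdot\nabla\psi}\le C\kappa^2/\lambda .
\end{equation}

\emph{Exponential moment.} The operator $e^Ye^{-H}$ is the time-ordered exponential of $Y-e^{sY}He^{-sY}$ over $0\le s\le1$. The conjugation multiplies each hopping term by $e^{\pm s\kappa(\chi(x)-\chi(y))}$, so $\Re(e^{sY}He^{-sY})\ge H-Y$. In each particle sector we use H\"older's inequality and the bound $\|e^A\|_n\le\|e^{\Re A}\|_n$ for Schatten norms \cite[Theorem IX.3.1]{Bh}. This gives $\Tr e^Ye^{-H}\le\Tr e^{-H_2}$. By convexity and \eqref{eq:first},
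\begin{equation}\label{eq:exp}
\log\av{e^Y}\le2\av Y_2\le C\kappa/\lambda .
\end{equation}

\emph{Second moment.} The expectation of $W-(\mu+\lambda)\cN$ in $\av\cdot$ is at most its expectation in the Gibbs state of $\cK+\lambda\cN$, whose density is $O(\cL)$. Hence $\lambda\rho_2\lesssim\sigma(\rho+1)$. Let $\Delta$ be a cell of side about $\kappa^{-1/2}$ and $q=\av{\cN_\Delta^2}/|\Delta|^2$. In each sector of $\cN_\Delta$ apply Lemma~\ref{lem:stab} with $\theta=C\lambda\cL$ and $m=c\lambda\cN_\Delta/|\Delta|+\theta\kappa$. With \eqref{eq:first} we get
\[
\lambda q\le C\big(\theta\kappa^2/\lambda+\lambda\rho_2\big)\lesssim\mu^2+\lambda+\sigma(\sqrt q+1).
\]
So $\lambda^2q\lesssim\sigma^2$, and $\av{Y^2}\le Cq$ by translation invariance. Finally, \eqref{eq:exp} implies $\av{Y^j}\le(C\kappa/\lambda)^{j-2}\av{Y^2}+C_j$.
\end{proof}

\subsection{Bounds on diagrams}

Let $\psi(z)=e^{\tau H}\psi(x)e^{-\tau H}$ and $\bar\psi(z)=e^{\tau H}\psi^*(x)e^{-\tau H}$. Products inside $\av\cdot$ are time ordered, and normal ordered at equal times. They are periodic in each time. The expectation of a monomial is nonnegative, because $\psi$, $\psi^*$ and $e^{-tH}$ have nonnegative matrix elements in the occupation basis. With $J=\lambda\bar\psi\psi^2-\mu\psi$, the equation of motion reads
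\begin{equation}\label{eq:SD}
(\partial_\tau-\Delta)\av{\psi(z)F}=\Big\langle\frac{\delta F}{\delta\bar\psi(z)}\Big\rangle-\av{J(z)F}.
\end{equation}
The same holds with $\psi,\bar\psi$ exchanged, $\partial_\tau$ replaced by $-\partial_\tau$, and $J$ by $\bar J=\lambda\bar\psi^2\psi-\mu\bar\psi$.

A \emph{diagram} is a connected directed graph with vertices $z_1=0,z_2,\dots,z_V$, together with $j$ \emph{legs} $\psi$ and $j$ legs $\bar\psi$. A leg sits at a vertex, or is averaged over time at the spatial position of a vertex. A line from $z_l$ to $z_i$ carries a kernel of modulus $\lesssim\Theta(z_i-z_l)$. At each vertex, the number of incoming lines plus the number of legs $\psi$ is at most two. The \emph{value} of the diagram is the integral over $z_2,\dots,z_V$ of the kernels times the expectation of the legs.

\begin{lemma}\label{lem:diag}
For fixed $j$,
\begin{equation}\label{eq:point}
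\Big\langle\prod_{i=1}^j\psi(z_i)\bar\psi(w_i)\Big\rangle\lesssim s_j\sum_\pi\prod_{(i,l)\in\pi}\Theta(z_i-w_l),
\end{equation}
where $\pi$ runs over all partial pairings, including the empty one. For fixed $V$, the value of a diagram is $\lesssim s_j$ in modulus. If $b\le1$, a polynomial weight in the spatial variables may be included.
\end{lemma}

\begin{proof}
By positivity, $-\av{JF}\le\kappa\av{\psi F}$ for a monomial $F$. Integrate \eqref{eq:SD} backwards from $z_i$ over a time $s\in[\kappa^{-1},\kappa^{-1}+1)$, chosen so that we arrive at an integer time. Since $q_s\le C\kappa\chi$, the factor $\psi(z_i)$ is bounded by a multiple of $\kappa\int\chi(x_i-y)\psi(0,y)\dd y$, plus contractions with the $\bar\psi(w_l)$. The kernel of a contraction is a sum of at most $\kappa^{-1}+2$ heat kernels at times that differ by integers. It is therefore at most $C(\Theta(z_i-w_l)+\cL)$.

Do this for every $\psi$, and then move every remaining $\bar\psi$ forwards in the same way. The contractions that now arise involve a smeared $\psi$ and are $O(\cL)$. We are left with normal ordered products of smeared fields at time zero. By the Cauchy--Schwarz and H\"older inequalities and translation invariance, these are at most $Cs_j$. This proves \eqref{eq:point}.

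Insert \eqref{eq:point} into a diagram. Pairings within one vertex, or involving a time-averaged leg, are $O(\cL)$. The other pairings become new lines, and each vertex still has at most two incoming lines. If $b\ge1$, then $\Theta$ is bounded and integrable, and we integrate along a spanning tree.

Let $b\le1$. A spanning tree supplies a factor $e^{-c\sum_{i,l}|x_i-x_l|}$, at the price of a smaller $c$ in $\Theta$. Split each line into a short part, $\tau<1/(V+1)$, and a bounded part. Short lines form no directed cycle, since the times around a cycle add up to an integer. By translation invariance we may fix a vertex without incoming short lines. We then integrate, one after the other, vertices without outgoing short lines. Each integration costs at most $C\cL$, because $\int\Theta\le C$ and
\[
\int\Theta(z-z')\Theta(z-z'')\dd z\le C\int_0^1\frac{\dd\tau}{\tau+b^2}\le C\cL.\qedhere
\]
\end{proof}

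In particular $\lambda\rho\lesssim\sigma$ and $\lambda^2\rho_2\lesssim\sigma^2$.

\subsection{The virial}\label{sec:vir}

\begin{lemma}\label{lem:vir}
Let $\cA=L^{-2}\av{\cK-\mu\cN+2W}$, $A_0=\int_kh(1,e_k)$ and $A_1=U(0)$. Then
\[
\cA=A_0-(2\lambda\rho-\mu)A_1+\cR,\qquad|\cR|\lesssim\sigma^2 .
\]
If $b\le g^{M-1}$, then up to an error $\lesssim\sigma^2(\kappa^{1/2}+g)$,
\begin{equation}\label{eq:R}
\cR=\frac{\mu^2-4\lambda\mu\rho}{16\pi}+\lambda^2\Big[\Big(\frac{y_0-\ell}2-\frac1{16\pi}\Big)\rho_2+\Big(\frac\ell{2\pi}+2i_{20}+4i_{11}\Big)\rho+2i_{21}\Big].
\end{equation}
\end{lemma}

\begin{proof}
We have $\cA=-\partial_\tau\av{\psi(\tau,0)\bar\psi(0)}$ at $\tau=0^-$. By \eqref{eq:SD}, applied to both fields, the two-point function minus its time average equals
\[
C'-(2\lambda\rho-\mu)\,C'*C'+C'*C'*\av{J(\cdot)\bar J(0)} .
\]
This gives the first identity, with $\cR=\int U(-z)\av{J(z)\bar J(0)}\dd z$.

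\emph{Step 1: the time-dependent part is Gaussian.} Write $\psi=\phi+\psi'$, where $\phi(x)=\int_0^1\psi(\tau,x)\dd\tau$, and expand $J$ and $\bar J$. Since $U$ has zero time average, every surviving term has a primed leg. By \eqref{eq:SD},
\[
\av{\psi'(z)F}=\int C'(z-w)\Big\langle\frac{\delta F}{\delta\bar\psi(w)}-J(w)F\Big\rangle\dd w,
\]
and similarly for $\bar\psi'$. As $C'$ also has zero time average, the first term contracts $\psi'(z)$ only with primed legs. For the same reason, the new vertex $J(w)$ carries at least one primed leg. We repeat this operation until no primed leg is left or there are $n$ vertices. Here $n$ is fixed and so large that $\kappa^n\le\lambda^4$. Writing $\psi'=\psi-\phi$ at the end, all terms become diagrams.

Consider a diagram with $V\ge2$ vertices, of which $V_4$ are quartic. Its coefficient is at most $\lambda^{V_4}\sigma^{V-V_4}$. If there was no contraction, it is a tree and $j=V_4+1$. Otherwise $j\le V_4$. A diagram without primed legs must contain a contraction, so by Lemmas~\ref{lem:mom} and~\ref{lem:diag} it is $\lesssim\sigma^2\kappa^{V-2}$. A diagram with $V=n$ is $\lesssim\lambda^{-1}\kappa^{n+1}\le\sigma^2\kappa$.

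Thus $|\cR|\lesssim\sigma^2$, and up to an error $\lesssim\sigma^2\kappa$ only the terms without new vertices remain. These are obtained by treating $\psi'$ with Wick's rule, with covariance $C'$ and independently of $\phi$. The same expansion shows that $\lambda\rho$ and $\lambda\rho_2$ are given by this rule up to errors $\lesssim\sigma^2$.

\emph{Step 2: the static part.} Let $b\le g^{M-1}$. The remaining terms of $\cR$ have at least one contraction between the two vertices. They contain four legs $\phi,\bar\phi$ with coefficient $\lesssim\lambda^2$, or two legs with coefficient $\lesssim\lambda\sigma$, or none. The legs sit at $x$ and at $0$, and the kernels are integrable against powers of $|x|$ by Lemma~\ref{lem:diag}. Let $G_\kappa=(-\Delta+\kappa)^{-1}$. The time average of \eqref{eq:SD} gives
\[
\av{(\phi(x)-\phi(0))F}=\int\big(G_\kappa(x-y)-G_\kappa(y)\big)\Big\langle\frac{\delta F}{\delta\bar\phi(y)}+\Big(\kappa\phi(y)-\int_0^1J(\tau,y)\dd\tau\Big)F\Big\rangle\dd y .
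\]
We use this to move the legs from $x$ to $0$, one at a time. We have
\[
\|G_\kappa(x-\cdot)-G_\kappa\|_1\le C|x|\kappa^{-1/2},\qquad|G_\kappa(x)-G_\kappa(0)-G_0(x)|\lesssim\kappa x^2 .
\]
If there are $j$ pairs of legs, \eqref{eq:point} bounds the terms with $\kappa\phi$ and $J$ by $\lesssim|x|\kappa^{-1/2}(\kappa s_j+\lambda s_{j+1})$. After multiplication by the coefficient this is $\lesssim|x|\sigma^2\kappa^{1/2}$. The contractions give exactly the recursion satisfied by $u+\zeta(x)$. Here $u$ is a constant with the moments of $\phi(0)$, and $\zeta$ is independent of $u$ and obeys Wick's rule with covariance $G_0$.

\emph{Step 3: evaluation.} Up to the stated error, we may now compute $\cR$, and the quantities $\rho,\rho_2$ in \eqref{eq:R}, for a field that is a constant plus a formal Gaussian of covariance $G(z)+C'(0)$. For such a field, Wick's rule gives
\begin{align*}
\av{J(z)\bar J(0)}&=\sum_{j,l}\frac{G(z)^jG(-z)^l}{j!\,l!}\big\langle|\partial_\psi^j\partial_{\bar\psi}^lJ(0)|^2\big\rangle\\
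&=\text{const}+(4\lambda^2\rho_2-4\lambda\mu\rho+\mu^2)G(z)+\lambda^2\rho_2G(-z)\\
&\qquad+\lambda^2\big[2\rho\,G(z)^2+4\rho\,G(z)G(-z)+2G(z)^2G(-z)\big].
\end{align*}
Integrating against $U(-z)$ and using Lemma~\ref{lem:I} yields \eqref{eq:R}.
\end{proof}

\subsection{The flow to the classical field}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Call the given temperature $T_0$ and choose units with $g_{T_0}T_0=1$. Then $T_0\approx1/g$, $\log T_0=4\pi\omega$, and the classical lattice spacing is $b$. We keep $b$, $g$, $X$ and $\omega$ fixed, let $T$ increase, and write a dot for $T\partial_T$. Put
\[
\Sigma(T)=\int_k\Big(\frac1{e_k}-\frac{\beta}{e^{\beta e_k}-1}\Big),\qquad\Omega_0(T)=-\int_k\log(1-e^{-\beta e_k}).
\]
In these units $\beta A_1=-\dot\Sigma\in[0,C]$ and $\beta A_0=\dot\Omega_0$. For $T\le T_0^2$ we have, up to negligible lattice errors,
\begin{equation}\label{eq:early}
\Sigma=D_b-\frac{\log T}{4\pi},\qquad\dot\Sigma=-\frac1{4\pi},\qquad\dot\ell=-\frac1{8\pi},\qquad\Omega_0=\frac\pi{24}T .
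\end{equation}
Define $\lambda(T)$ and $\mu(T)$ by
\begin{equation}\label{eq:path}
\frac1\lambda=T+y_0-\ell(T),\qquad\mu\Big(1+\frac1{4\pi T}\Big)+\frac{c_1}T+2\Sigma(T)=A .
\end{equation}
The constant $A$ is fixed by the given $\mu$ at $T_0$, so $A=X+2D_b$ up to a lattice error. The path starts at the given model, and we follow it up to $T_1=b^{-10}$. With $S=1+|\mu(T_0)|$ we have $|\mu(T)|\lesssim S$. After rescaling to unit temperature, \eqref{eq:ass} holds along the whole path, with $\sigma\lesssim S/T$ and $\kappa\lesssim S/T+T^{-1/2}$.

Let $\Omega=\beta p^b$ and $\nu=\lambda T$. Differentiating the partition function gives
\[
\dot\Omega=\beta\Big(\cA+\dot\mu\rho-\frac{\dot\nu}\nu\,\frac\lambda2\rho_2\Big),\qquad\frac{\dot\nu}\nu=\lambda(y_0-\ell+\dot\ell).
\]
We insert Lemma~\ref{lem:vir}. First let $T\le T_0^2$. By \eqref{eq:R} and \eqref{eq:early}, the terms with $\rho_2$ cancel. The coefficient of $\beta\rho$ is
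\[
\dot\mu-\frac T{2\pi}(\lambda-\lambda^2\ell)-\frac{\lambda\mu}{4\pi}+\lambda^2T(2i_{20}+4i_{11}).
\]
By \eqref{eq:path}, up to errors $\lesssim S/T^2$,
\[
T(\lambda-\lambda^2\ell)=1-\frac{y_0}T,\qquad\dot\mu=\frac1{2\pi}+\frac1T\Big(\frac\mu{4\pi}+c_1-\frac1{8\pi^2}\Big).
\]
The definition of $c_1$ makes this coefficient $\lesssim S/T^2$. For $T\ge T_0^2$ we only use $|\cR|\lesssim S^2$ and $|\dot\mu-2\lambda A_1|\lesssim S/T$. Recall that $\beta\rho\lesssim S$. In both cases
\[
\dot\Omega-\dot\Omega_0=-\mu\dot\Sigma+\frac1T\Big(\frac{\mu^2}{16\pi}+2i_{21}\Big)+\mathrm{err},
\]
where $|\mathrm{err}|\lesssim S^2(\kappa^{1/2}+g)/T$ in the first case and $|\mathrm{err}|\lesssim S^2/T$ in the second. Hence
\begin{equation}\label{eq:err}
\int_{T_0}^{T_1}|\mathrm{err}|\frac{\dd T}T\lesssim\frac{S^2}{T_0}\Big(g^{1/4}+(S/T_0)^{1/2}\Big).
\end{equation}
The preceding computation is done in finite volume, and $L\to\infty$ is taken after integration.

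At $T_1$ we use the Berezin--Lieb inequalities \cite{Sim}. They place the partition function between the classical integrals of the normal and the anti-normal symbol. These symbols differ by a shift $2\lambda b^{-2}$ of $\mu$ and by $O(b^{-4})$ per unit volume. Substitute $\psi=\sqrt T\phi$. The classical pressure is convex in its mass and coupling parameters. Comparison with the free field of unit mass bounds it by $C(A^2+\cL^2)$, so it is locally Lipschitz with a constant $g^{-C}$. We conclude that $\Omega(T_1)-\Omega_0(T_1)=\cP_b(X+2D_b)$ up to a negligible error.

It remains to integrate. Put $\tilde\mu=A-2\Sigma$, so that $\mu=\tilde\mu-(\tilde\mu/4\pi+c_1)/T+O(S\cL/T^2)$. Since $\Sigma(T_0)=D_b-\omega$ and $\Sigma(T_1)$ is negligible,
\[
-\int_{T_0}^{T_1}\tilde\mu\dot\Sigma\,\frac{\dd T}T=\int_0^{D_b-\omega}(A-2s)\dd s=XD_b+D_b^2-\omega X-\omega^2 .
\]
In the other terms we may use $\tilde\mu(T)=\tilde\mu(T_0)+\frac1{2\pi}\log(T/T_0)$, within the error \eqref{eq:err}. They contribute
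\[
\int_{T_0}^\infty\Big(\frac{\tilde\mu^2}{16\pi}-\frac{\tilde\mu}{16\pi^2}+c_2\Big)\frac{\dd T}{T^2}=\frac1{T_0}\Big(\frac{\tilde\mu(T_0)^2}{16\pi}+c_2\Big).
\]
Therefore, up to the error \eqref{eq:err},
\[
\Omega(T_0)=\frac\pi{24}T_0+P_b(X)+\omega X+\omega^2-\frac1{T_0}\Big(\frac{\mu^2}{16\pi}+c_2\Big).
\]
Multiplying by $T_0$ and restoring the units proves the lemma.
\end{proof}

\section{Proof of Lemma~\ref{lem:low}}

Choose units with $\mu=1$ and put $T_+=\max(1,T)$. The quadratic Hamiltonian
\[
\mathbb H=\cK+\int\Big(\xi^*\xi+\frac12(\xi^2+\xi^{*2})\Big)
\]
has pressure $\int_kF(e_k)$, where
\[
F(\epsilon)=\tfrac12\big(\epsilon+1-\sqrt{\epsilon^2+2\epsilon}\big)-T\log\big(1-e^{-\beta\sqrt{\epsilon^2+2\epsilon}}\big)
\]
is positive and decreasing. The function $F(\epsilon)-1/(4(\epsilon+E))$ decays like $\epsilon^{-2}$. Integrating it and using \eqref{eq:lattice} gives $\frac1{2\lambda}+\int_kF(e_k)=p_B$ up to a lattice error.

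\paragraph{Lower bound.} Write $\psi=\lambda^{-1/2}+\xi$ on a large torus. Then $H^b-\cN$ equals $-L^2/2\lambda+\mathbb H$ plus a cubic term and $\frac\lambda2\int\xi^{*2}\xi^2$. As a trial state take the Gibbs state of $\mathbb H+g\int\xi^*\xi$. In this state $\av{\xi^*\xi}$ and $|\av{\xi^2}|$ are at most $CT_+\cL$. The cubic term vanishes, and the quartic term costs $CgT_+^2\cL^2$ per unit volume. The added mass changes the pressure by at most $CgT_+\cL$. This proves the first claim.

\paragraph{Upper bound.} Now $T\le g^{-1/1000}$. By Neumann bracketing,
\[
p^b\le T|B|^{-1}\log\Tr e^{-\beta(\cK_B+W_B-\cN_B)},
\]
where we take a square $B$ of side about $g^{-1/100}$. We drop the index $B$, fix the particle number $N$, and put $m=\lambda N/|B|$. In each sector $T\log\Tr e^{-\beta\cK/4}\le C|B|T_+^2$. If $m>10$, Lemma~\ref{lem:stab} gives $\cK+W-N\ge\frac12(\cK+N)$, so these sectors are negligible. For all $N$ it gives
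\begin{equation}\label{eq:crude}
\cK+W-N\ge-\frac{|B|}{2\lambda}+\frac12\cK-C|B|\cL .
\end{equation}

Let $m\le10$. Write $\psi=|B|^{-1/2}a_0+\xi$, $\cN_+=\int\xi^*\xi$ and $\Pi=\int\xi^2=\sum_{k\ne0}a_k^2$, using the real Neumann basis. As in \cite{LNSS}, identify the $N$-particle space with a subspace of the Fock space of the nonzero modes. Then
\begin{align*}
W-N&=\frac{|B|}{2\lambda}\big((m-1)^2-1\big)-\frac m2+m\cN_++\frac12(\tilde m\Pi+\hc)+Q_3+Q_4+O\Big(\frac{\lambda\cN_+^2}{|B|}\Big),\\
Q_3&=\lambda|B|^{-1/2}a_0^*\int\xi^*\xi^2+\hc,\qquad Q_4=\frac\lambda2\int\xi^{*2}\xi^2,
\end{align*}
where $\tilde m$ is a function of $\cN_+$ with $|\tilde m-m|\le C\lambda(\cN_++1)/|B|$. From $\sum_{k\ne0}e_k^{-1}\le C|B|\cL$ we get $\xi^*(x)\xi(x)\le C\cL\cK$. Consequently, in any state,
\[
\av{Q_4}\le C\lambda\cL\av{\cN_+\cK},\qquad\av{\Pi^*\Pi}\le C|B|\cL\av{\cN_+\cK},\qquad|\av{Q_3}|^2\le C\av{\cN_+}\av{Q_4}.
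\]
Put $\cM=g^{-1/10}$. On states with $\cN_+\le3\cM$ we have $\pm Q_3\le g^{1/3}(\cK+1)$. The term $|B|(m-1)^2/2\lambda$ allows us to replace $m$ by $1$ in the quadratic terms, at the cost $C\lambda(\cM^2+\cL\cM\cK)$. So on these states
\begin{equation}\label{eq:fine}
\cK+W-N\ge-\frac{|B|}{2\lambda}+\mathbb H-Cg^{1/3}\cK-C .
\end{equation}

Let $f_1^2+f_2^2=1$ be smooth functions of $\cN_+/\cM$, with $f_1=0$ for $\cN_+\ge2\cM$ and $f_2=0$ for $\cN_+\le\cM$. Only $\Pi$ and $Q_3$ change $\cN_+$. The IMS localization error is therefore at most
\[
C\cM^{-2}(\cM\cK+|B|\cL)\le C(\cM^{-1}\cK+1).
\]
The map $\Psi\mapsto f_1\Psi\oplus f_2\Psi$ is an isometry, so the trace is bounded by the sum of the two localized traces. On the range of $f_2$ we have $\cK\ge c\cM/|B|\gg|B|(T_+^2+\cL)$. By \eqref{eq:crude}, this part contributes at most $e^{\beta|B|/2\lambda}$. On the range of $f_1$ we use \eqref{eq:fine}. There are at most $10|B|/\lambda+1$ sectors, and hence
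\[
p^b\le\frac1{2\lambda}+\frac1{|B|}\sum_{k\ne0}F\big((1-C\cM^{-1})e_k\big)+\frac{CT_+\cL}{|B|}.
\]
As $F$ is decreasing, the sum over Neumann momenta is bounded by the integral plus the contribution of the two axes. The second term is thus at most
\[
\int_kF(e_k)+C\cM^{-1}(T_+^2+\cL)+CT_+^{3/2}|B|^{-1/2}.
\]
All errors are $O(g^{1/200})$. \qed

\section{Proof of Lemma~\ref{lem:large}}

In this section $\cL=\log X$ and $A=X+2D_b=X+O(\cL)$. We have
\[
\int_k\log(1+2A/e_k)=2A\Big(D_b+\frac{1-\log2A}{4\pi}\Big)+O(1).
\]
It therefore suffices to show that
\begin{equation}\label{eq:oneloop}
\cP_b(A)=\frac{A^2}2-\frac12\int_k\log(1+2A/e_k)+O(\cL^2).
\end{equation}
After extracting $A^2/2$, the potential is $\frac12(|\phi|^2-A)^2$.

For the lower bound write $\phi=\sqrt A+\xi_1+i\xi_2$. Apply Jensen's inequality with the Gaussian measure of action $\int(|\nabla\xi|^2+2A\xi_1^2+\xi_2^2)$. The cubic term has mean zero. The quartic term and the added mass cost $O(\cL^2)$.

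For the upper bound take a torus of side $L\approx b^{-10}$ with an even number of sites per side, and let $Z$ be its partition function. The transfer operator is positive, so doubling a side at most squares $Z$. Hence $L^{-2}\log Z$ bounds the infinite-volume limit from above. Write $\phi=e^{i\vartheta}(r+\xi_1+i\xi_2)$, where $re^{i\vartheta}$ is the spatial mean of $\phi$, and put $s=r^2-A$. Gaussian domination \cite{FSS} states that
\[
\bE\,e^{\int u\Re\phi}\le e^{\frac14\av{u,(-\Delta)^{-1}u}}\qquad\text{for real }u\text{ with }\int u=0,
\]
and likewise for $\operatorname{Im}\phi$. It implies $\bE|\xi(x)|^4\le C\cL^2$. Since $\int\xi_1=0$,
\[
\frac12\int(|\phi|^2-A)^2\ge\int\Big(\frac{s^2}4-\frac{|\xi|^4}2+2r^2\xi_1^2\Big)+Q,\qquad Q=2r\int\xi_1|\xi|^2 .
\]
Let $\gamma_r$ be the Gaussian measure for $\xi$ with action $\int(|\nabla\xi|^2+2r^2\xi_1^2)$, and let $Z_r$ be its partition function. Then $\log Z_r\le\log Z_{\sqrt A}+CL^2\cL|s|$. We compare the Gibbs measure with the measure in which the mean has density proportional to $e^{-L^2s^2/8}$ and, given the mean, $\xi$ has law $\gamma_r$. The chain rule for relative entropy and $C\cL|s|\le s^2/8+C\cL^2$ give
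\[
\log Z\le\log Z_{\sqrt A}+CL^2\cL^2-\bE Q-\bE\,\mathrm{Ent}.
\]
Here $\mathrm{Ent}$ is the entropy of the conditional law of $\xi_1$, given the mean and $\xi_2$, relative to its law under $\gamma_r$.

Talagrand's transport inequality \cite{Tal} provides a conditional coupling of $\xi_1$ with such a Gaussian $\tilde\xi_1$, for which $2\bE\,r^2\|\xi_1-\tilde\xi_1\|_2^2\le\bE\,\mathrm{Ent}$. Since $Q$ is odd in $\xi_1$, it has mean zero when $\xi_1$ is replaced by $\tilde\xi_1$. Therefore
\[
|\bE Q|\le C\,\bE\Big[r\|\xi_1-\tilde\xi_1\|_2\,\big\||\xi|^2+\tilde\xi_1^2\big\|_2\Big]\le\bE\,\mathrm{Ent}+CL^2\cL^2 .
\]
So $\log Z\le\log Z_{\sqrt A}+CL^2\cL^2$. Replacing the momentum sums by integrals gives \eqref{eq:oneloop}. \qed

\section{Proof of Proposition~\ref{prop:lattice}}

Choose units with $E=1$. Then $R$ is smaller than any power of $g$. Let $p_L$ and $p_L^b$ be the pressures on the torus of side $L$, where $L$ is a multiple of $b$. We first reduce to such a torus by the method of \cite{Rob}.

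\begin{lemma}\label{lem:loc}
For $1\le d\le L/10$,
\[
p(\mu)\le(1+Cd/L)\,p_L(\mu+C/d^2),\qquad p_L(\mu)\le(1+Cd/L)\,p(\mu+C/d^2).
\]
The same holds for $p^b$ and $p_L^b$.
\end{lemma}

\begin{proof}
Take $\chi$ supported in a square $Q$ of side $l+2d$, with $|\nabla\chi|\le C/d$ and $\sum_{j\in\Z^2}\chi(x-jl)^2=1$. For the torus of side $nl$, the map $u\mapsto(\chi\,u(\cdot+jl))_{j\in\Z_n^2}$ is an isometry into $n^2$ copies of $L^2(Q)$. Its second quantization raises the kinetic energy by at most $C\cN/d^2$. It does not raise the interaction, as particles in different copies do not interact. By the min-max principle,
\[
Z^{\rm per}_{nl}(\mu)\le Z_Q^{\rm Dir}(\mu+C/d^2)^{n^2}.
\]
Conversely, placing copies of $Q$ at distance $d$ gives $(Z^{\rm Dir}_Q)^{n^2}\le Z^{\rm per}_{n(l+3d)}$. Use these inequalities with $n=1$ and with $n\to\infty$. The proof on the lattice is identical.
\end{proof}

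From now on $d\approx g^{-6}$ and $L\approx g^{-17}$. In the finite torus we may assume that $v$ is bounded. Indeed, the partition function and the scattering length of $\min(v,n)$ converge to those of $v$, and our constants depend only on $R/\fa$. We embed lattice functions into $L^2$ as step functions and extend lattice resolvents and semigroups by zero. No symmetry is imposed in the next two lemmas.

\begin{lemma}\label{lem:two}
For $N=1,2$ and $0<\tau\le1$ we have $\|e^{-\tau H_N}-e^{-\tau H_N^b}\|\le C\tau^{-C}b^c$.
\end{lemma}

\begin{proof}
The function $s\mapsto e^{-\tau(1/s-1)}$ is operator Lipschitz on $[0,1]$ with constant $C\tau^{-C}$. So it suffices to compare the resolvents at $-1$. On the range of the lattice resolvent, the step function embedding differs by $O(b)$ from the embedding by Fourier series, and we use the latter. The case $N=1$ is then immediate.

Let $N=2$ and fix the total momentum $K$. If $|K|>b^{-1/4}$, both resolvents are $O(b^{1/2})$. Otherwise put $\zeta=1+K^2/2$. In the continuum we must invert $-2\Delta+v+\zeta$, with periodic or antiperiodic boundary conditions in each direction. Let $G_\zeta$ be the Green function of $-2\Delta+\zeta$. It equals $\frac1{4\pi}K_0(\sqrt{\zeta/2}\,|x|)$ plus images, which are $O(e^{-cL})$ near the origin. We claim that both resolvents are close to that of a point interaction \cite{AGHH},
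\begin{equation}\label{eq:krein}
(-2\Delta+\zeta)^{-1}-t\,|G_\zeta\rangle\langle G_\zeta|,\qquad t=g(\zeta/2)+O(e^{-cL}).
\end{equation}
On the lattice the interaction has rank one in each fiber. The resolvent therefore has the form \eqref{eq:krein}, with the lattice Green function and with
\[
t^{-1}=\lambda^{-1}+L^{-2}\sum_k(e_k+e_{K-k}+1)^{-1}=\lambda^{-1}+\ell(\zeta/2)+O(b^c)=g(\zeta/2)^{-1}+O(b^c).
\]
The lattice and continuum Green functions differ by $O(b^c)$ in $L^2$, which proves the claim there.

In the continuum let $u$ be \eqref{eq:krein} applied to $h$, with $\|h\|_2=1$. We fix the term $O(e^{-cL})$ in $t$ so that near the origin
\[
u=\alpha\log(|x|/\fa)+w,\qquad w(0)=0,\qquad-2\Delta w=h-\zeta u .
\]
Then $|\alpha|+\|w\|_{H^2(B(0,1))}\le C\zeta^C$. Let $\vartheta$ be a cutoff equal to $1$ on $B(0,R)$ and supported in $B(0,2R)$. Define $\tilde u$ by replacing $u$ near the origin with $\alpha\varphi+(1-\vartheta)w$, where $\varphi$ is the scattering solution. Then
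\[
(-2\Delta+v+\zeta)\tilde u-h=2\Delta(\vartheta w)+\zeta(\tilde u-u).
\]
By Sobolev's inequality, $\|\nabla(\vartheta w)\|_2+\|\tilde u-u\|_2\le C\zeta^CR^{1/2}$. Since $v\ge0$, the resolvent is bounded from $H^{-1}$ to $L^2$. So it differs from \eqref{eq:krein} by $C\zeta^CR^{1/2}\le Cb$.
\end{proof}

\begin{lemma}\label{lem:N}
For all $N$ and $0<t\le1$ we have $\|e^{-tH_N}-e^{-tH_N^b}\|\le CN^4t^{-C}b^c$.
\end{lemma}

\begin{proof}
We may assume that $t$ exceeds a small power of $b$. Let $\tau=t/n$ be comparable to a small power of $b$, and put $r=\tau^{2/5}$. Write $S(s)=e^{-sH_N}$. Let $S_0$ be the free semigroup at time $\tau$, and $S_e$ the one in which only the pair $e$ interacts. The Feynman--Kac weight has the form $\prod_e(1-u_e)$ with $0\le u_e\le1$, and
\[
0\le\prod_e(1-u_e)-1+\sum_eu_e\le\sum_{e\ne e'}u_eu_{e'} .
\]
Hence $S(\tau)=S_0+\sum_e(S_e-S_0)+\cE$. The kernel of $\cE$ is nonnegative and bounded by the contribution of paths along which two different pairs $e,e'$ interact.

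Paths on which one of the particles involved moves farther than $r$ contribute $O(e^{-c\tau^{-1/10}})$ in norm, by Schur's test. The other paths start and end in the set $B_{ee'}$ where both pairs are within distance $4r$. Therefore
\[
|\av{\Psi,\cE\Phi}|\le\sum_{e\ne e'}\|1_{B_{ee'}}\Psi\|\,\|1_{B_{ee'}}\Phi\|+CN^4\tau^2\|\Psi\|\|\Phi\| .
\]
Given all other positions, $B_{ee'}$ confines two particles to disks of radius $4r$. Domination by the free heat kernel thus gives $\|1_{B_{ee'}}S(s)\|\le Cr^2/s$ for $s\le1$. All of this holds equally for the lattice semigroup $S^b$. Now write
\[
S(t)-S^b(t)=\sum_{j=0}^{n-1}S(\tau)^j\big(S(\tau)-S^b(\tau)\big)S^b(\tau)^{n-1-j}.
\]
By Lemma~\ref{lem:two}, the free and one-pair terms contribute at most $CN^3\tau^{-C}b^c$. The remainders contribute at most
\[
CN^4t^{-1}\big(r^2+r^4\tau^{-1}|\log\tau|\big)\le CN^4t^{-1}\tau^{1/2}.\qedhere
\]
\end{proof}

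\begin{proof}[Proof of Proposition~\ref{prop:lattice}]
Let $|\mu|\le3/2$ and $T\le1$. Put $n=\lceil CL^2/g\rceil$ with a large $C$, and $E_*=20n$. Apply Lemma~\ref{lem:N} with $t=1/E_*$ on symmetric functions, for $N\le n$. If $M$ is large, Weyl's inequality shows that the $j$-th eigenvalues of $H_N$ and $H_N^b$ differ by at most $1$ whenever one of them is below $E_*$.

Lemma~\ref{lem:stab} gives $H_n^b\ge9n$, and hence $H_n\ge8n$. By superadditivity, both Hamiltonians are at least $\frac12\cK+2N$ for $N\ge n$. In each bosonic sector $\Tr e^{-\beta\cK/2}\le e^{CL^2}$. It follows that the sectors $N>n$ and the eigenvalues above $E_*$ contribute at most $2$ to either partition function. Both partition functions are at least $1$, and so
\[
|p_L(\mu)-p_L^b(\mu)|\le CL^{-2}.
\]
By Lemma~\ref{lem:stab}, $0\le p^b\le C/g$ for $|\mu|\le2$. By convexity, $p^b$ is then Lipschitz with constant $C/g$ for $|\mu|\le3/2$. Applying Lemma~\ref{lem:loc} to both models, we obtain for $|\mu|\le1$
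\[
|p-p^b|\le Cg^{-1}(d/L+d^{-2})+CL^{-2}\le Cg^{10}.\qedhere
\]
\end{proof}

\end{document}
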